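# The exact multivariable Schur–Horn theorem in II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a masa in a II₁ factor $M$, with trace-preserving expectation $E$. Let $S$ be a tuple of commuting self-adjoint elements of $M$, and let $a$ be a self-adjoint tuple in $A$. We prove that $E(u^*Su)=a$ for some unitary $u$ whenever the distributions of $a$ and $S$ have an absolutely continuous martingale coupling. In particular, we prove the multivariable carpenter conjecture of Massey and Ravichandran. For every masa in every separable II₁ factor, no weaker condition on the two distributions suffices. In the separable case we also determine exactly which tuples $S$ satisfy the multivariable Arveson–Kadison statement.

## 1. Introduction

Throughout, $M$ is a II₁ factor with trace $\tau$, $A\subset M$ is a masa, and $E=E_A$ is the trace-preserving conditional expectation. A *tuple* is a finite sequence $S=(S_1,\dots,S_n)$ of self-adjoint elements. Maps act on tuples coordinatewise.

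A commuting tuple has a distribution $\mu_S(X)=\tau(1_X(S))$ on $\mathbb R^n$. For compactly supported probability measures, write $\mu\preceq\nu$ if $\int\varphi\,d\mu\le\int\varphi\,d\nu$ for every convex $\varphi:\mathbb R^n\to\mathbb R$. *Joint majorization* $a\prec S$ means $\mu_a\preceq\mu_S$; see [AM, MR] for equivalent definitions.

Let $\mathcal O(S)$ be the norm closure of the joint unitary orbit of $S$. For commuting $S$, it consists of the commuting tuples with distribution $\mu_S$. Put
$$\mathcal D(S)=\{E(u^*Su):u\in\mathcal U(M)\},\qquad \mathcal K(S)=\{a\in A_{sa}^n:a\prec S\}.$$
Jensen's inequality gives $\mathcal D(S)\subset E(\mathcal O(S))\subset\mathcal K(S)$. The Schur–Horn problem asks for the reverse inclusions.

### Previous results

For $n=1$, the problem was posed by Kadison [K] for projections and by Arveson and Kadison [AK] in general.

* Bhat and Ravichandran [BR] proved, for $n=1$, that $a\prec S$ implies $a\in\mathcal D(S)$ when **both** $a$ and $S$ have finite spectrum. Special masas were treated in [DFHS].
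* Ravichandran [R] proved the Arveson–Kadison conjecture: $E(\mathcal O(S))=\mathcal K(S)$ for $n=1$. An analogue for a single projection and subfactors of uniform infinite index was recently obtained in [BC].
* For $n\ge2$, Massey and Ravichandran [MR] proved the exact result when **both** tuples have finite spectrum, and showed that $\mathcal D(S)$ is always norm dense in $\mathcal K(S)$. Kennedy and Skoufranis [KS] independently obtained approximate results, including an approximate multivariable carpenter theorem.

Massey and Ravichandran also gave an example with $E(\mathcal O(S))\ne\mathcal K(S)$, and noted that the obstructions were not understood. They conjectured that every tuple of positive contractions in $A$ is the expectation of a tuple of commuting projections. To my knowledge this conjecture has remained open.

### New results

A *martingale kernel* from $\mu$ to $\nu$ is a Borel family $(\pi_x)$ of probability measures such that $\int\pi_x\,d\mu(x)=\nu$ and $\pi_x$ has barycenter $x$ for $\mu$-a.e. $x$. Strassen's theorem [St] says that such a kernel exists if and only if $\mu\preceq\nu$.

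**Definition.** Write $\mu\lhd\nu$ if there is a martingale kernel from $\mu$ to $\nu$ with $\pi_x\ll\nu$ for $\mu$-a.e. $x$.

Proposition 4 shows that $\mu\lhd\nu$ if and only if $\mu\preceq\rho\preceq\nu$ for some purely atomic $\rho$.

**Theorem A.** *Let $S$ be a commuting tuple in $M$ and let $a\in A^n_{sa}$. If $\mu_a\lhd\mu_S$, then $E(u^*Su)=a$ for some unitary $u\in M$.*

*More generally, the conclusion holds for any tuple $S$, commuting or not, such that $\mu_a\lhd\mu_{E_B(S)}$ for some masa $B\subset M$.*

**Corollary.** *Let $A$ be any masa in any II₁ factor.*

1. *If $a\prec S$ and **at least one** of $\mu_a,\mu_S$ is purely atomic, then $a\in\mathcal D(S)$.*
2. *If $\lambda_1,\dots,\lambda_m\in A_+$ have sum $1$, there are orthogonal projections $p_1,\dots,p_m\in M$ with sum $1$ and $E(p_i)=\lambda_i$.*
3. *(Massey–Ravichandran conjecture.) For positive contractions $a_1,\dots,a_n\in A$, there are commuting projections $P_1,\dots,P_n\in M$ with $E(P_i)=a_i$.*
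4. *For every commuting tuple $S$, every $a\in\mathcal K(S)$ and every $0\le t<1$, we have $ta+(1-t)\tau(S)\in\mathcal D(S)$.*

Parts 1 and 4 contain the exact and approximate theorems of [BR] and [MR] quoted above. The next theorem shows that the hypothesis of Theorem A is optimal.

**Theorem B.** *Suppose $M$ has separable predual. For every masa $A$ and every compactly supported probability measure $\nu$ on $\mathbb R^n$, there is a commuting tuple $T$ with $\mu_T=\nu$ and*
$$\mathcal D(T)=\{a\in A^n_{sa}:\mu_a\lhd\nu\}.$$
*Consequently, $a$ is a diagonal of every commuting tuple with distribution $\nu$ if and only if $\mu_a\lhd\nu$.*

Finally, we determine when majorization alone describes the diagonals.

**Theorem C.** *Suppose $M$ has separable predual. Let $A$ be any masa and $S$ a commuting tuple.*

1. *$\mathcal D(S)=\mathcal K(S)$ if and only if $\mu_S$ is purely atomic.*
2. *$E(\mathcal O(S))=\mathcal K(S)$ if and only if $\mu_S$ is purely atomic or is carried by an affine line.*

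The case $n=2$ gives the corresponding statements for normal operators.

The proof of Theorem A solves the problem on a fixed fraction of the identity and iterates, as in [BR]. It uses rotations with coefficients in $A$, as in [R]. The main new point is that the relation $\lhd$ can be preserved at every step.

**Conventions.** A *partition* of a projection is a finite or countable family of orthogonal projections with that sum. Distributions in a corner $qMq$ are computed with its normalized trace. If $e\in A$ is a nonzero projection, then $Ae$ is a masa in $eMe$, with expectation $E|_{eMe}$.

## 2. Three lemmas on II₁ factors

The first lemma is a form of the theorems of Lyapunov and Dvoretzky–Wald–Wolfowitz [DWW]. The proof is Lindenstrauss's extreme point argument [L].

**Lemma 1.** *Let $q\ne0$ be a projection, $B$ a masa in $qMq$, and $F\subset M$ a finite set containing $1$. Let $(g_j)$ be a finite or countable family in $B_+$ with sum $q$. Then there is a partition $(q_j)$ of $q$ in $B$ with $\tau(q_jx)=\tau(g_jx)$ for all $j$ and all $x\in F$.*

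*Proof.* Consider the families $(g_j')$ in $B_+$ with $\sum g_j'\le q$ and $\tau(g'_jx)=\tau(g_jx)$ for all $j$ and $x\in F$. They form a nonempty convex set, compact in the product of the weak* topologies. Since $1\in F$, each has sum $q$. Let $(q_j)$ be an extreme point.

Suppose $q_iq_j\ne0$ for some $i\ne j$. Then $q_i,q_j\ge\varepsilon p$ for some $\varepsilon>0$ and some nonzero projection $p\in B$. Since $Bp$ is infinite dimensional, it contains a self-adjoint $h\ne0$ with $\|h\|\le\varepsilon$ and $\tau(hx)=0$ for all $x\in F$. Replacing $(q_i,q_j)$ by $(q_i\pm h,q_j\mp h)$ contradicts extremality. So the $q_j$ are pairwise orthogonal. Their sum is $q$, so they are projections. ∎

The next lemma is due to Wen, Fang and Yao [WFY, Theorem 3.1], who obtain a finite partition. We include a short proof of the countable version. It uses Popa's local quantization theorem [P1, Theorem A.1.2]: *for finite $Y\subset M$ and $\eta>0$, there is a projection $p_0\ne0$ with $\|p_0yp_0-\tau(y)p_0\|_2\le\eta\|p_0\|_2$ for all $y\in Y$.*

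**Lemma 2.** *For every finite $F\subset M$ there is a partition $(p_l)$ of $1$ with $p_lxp_l=\tau(x)p_l$ for all $l$ and all $x\in F$. Consequently, there is a unitary $y$ with $E(y^*xy)=\tau(x)1$ for all $x\in F$.*

*Proof.* We first find one nonzero projection with the required property. Choose self-adjoint $x_0=1,x_1,\dots,x_d$ with $\tau(x_ix_j)=\delta_{ij}$ whose span contains $F$. Put $K=\sum\|x_j\|$, and fix $\varepsilon>0$ with $(d+1+K^3)\varepsilon\le\frac12$.

Apply local quantization to the products $x_ix_j$ with $\eta<\varepsilon/(d+1)$. Remove from $p_0$ the join of the spectral projections $1_{(\varepsilon,\infty)}(|p_0x_ix_jp_0-\delta_{ij}p_0|)$. By Chebyshev's inequality a nonzero projection $p$ remains. The elements $d_{ij}=px_ix_jp-\delta_{ij}p$ have norm at most $\varepsilon$.

Give $(pMp)_{sa}^{d+1}$ the maximum norm. For $h$ in this space put
$$w(h)=\sum_jx_jh_j,\qquad v(h)=p+w(h),\qquad \Psi(h)_i=v(h)^*x_iv(h)-\tau(x_i)p.$$
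Expanding gives
$$\Psi(h)_i-2h_i=d_{i0}+\sum_j(d_{ij}h_j+h_jd_{ij}^*)+w(h)^*x_iw(h).$$
So $R(h)=h-\frac12\Psi(h)$ satisfies $\|R(0)\|\le\varepsilon/2$. On the closed ball of radius $\varepsilon$, its Lipschitz constant is at most $(d+1+K^3)\varepsilon\le\frac12$. Hence $R$ has a fixed point $h$, and $v=v(h)$ satisfies $v^*x_iv=\tau(x_i)p$ for all $i$. Taking $i=0$ gives $v^*v=p$. The nonzero projection $vv^*$ has the required property.

Now take a maximal orthogonal family $(p_l)$ of such projections, and let $r=1-\sum p_l$. Then $\tau(rx)=\tau(r)\tau(x)$ for $x\in F$. If $r\neq0$, the preceding argument in $rMr$ contradicts maximality. So $r=0$.

Finally, choose a unitary $y$ with $y^*p_ly\in A$ for all $l$. Then $E(y^*xy)=\sum_lE(y^*p_lxp_ly)=\tau(x)1$. ∎

For a fixed tuple $S$, the *mean* of a nonzero projection $r$ is
$$m(r)=\tau(rS)/\tau(r)\in\mathbb R^n.$$

**Lemma 3.** *Let $S$ be any tuple, $f\in A$ a nonzero projection, and $r_1,\dots,r_N\in M$ orthogonal projections, each of trace $\tau(f)$. Let $\lambda_1,\dots,\lambda_N\in A_+$ have sum $f$. Then there is a partial isometry $v$ with*
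$$v^*v=f,\qquad vv^*\le\sum_j r_j,\qquad E(v^*Sv)=\sum_j\lambda_j\,m(r_j).$$

*Proof.* Choose $w_j$ with $w_j^*w_j=f$ and $w_jw_j^*=r_j$. For $j=2,\dots,N$ in turn, apply Lemma 1 in $Af$ with $g_1=g_2=f/2$. The difference of the two resulting projections is a unitary $s\in Af$ with $\tau(w_i^*Sw_js)=0$ for all $i<j$. Replace $w_j$ by $w_js$. After these steps, and by taking adjoints, $\tau(w_i^*Sw_j)=0$ whenever $i\ne j$.

Apply Lemma 2 in $fMf$ to the coordinates of all the $w_i^*Sw_j$. We get a unitary $y\in fMf$ with
$$E(y^*w_i^*Sw_jy)=\delta_{ij}\,m(r_j)f.$$
Since $E$ is $A$-bimodular, $v=\sum_jw_jy\lambda_j^{1/2}$ has the stated properties. ∎

## 3. The relation $\lhd$

A *flat* is an affine subspace of $\mathbb R^n$. For a probability measure $\sigma$, let $\operatorname{aff}\sigma$ be the smallest flat carrying $\sigma$.

**Proposition 4.** *For compactly supported probability measures $\mu,\nu$ on $\mathbb R^n$, the following are equivalent.*

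**(i)** $\mu\lhd\nu$.

**(ii)** *There is a martingale kernel from $\mu$ to $\nu$ for which $\operatorname{aff}\pi_x$ takes only countably many values outside a $\mu$-null set.*

**(iii)** *There are countably many disjoint Borel sets $X_k$, with $\alpha_k=\mu(X_k)>0$ and $\sum\alpha_k=1$, together with vectors $c_k,z_{k1},\dots,z_{kn}$, Borel functions $t_{ki}:X_k\to[-\frac1{2n},\frac1{2n}]$, and probability measures $\sigma_{ki}^\pm$ with barycenters $c_k\pm z_{ki}$, such that*
$$x=c_k+\sum_{i=1}^nt_{ki}(x)z_{ki}\ \ (x\in X_k),\qquad \int_{X_k}t_{ki}\,d\mu=0,\qquad \nu=\sum_{k,i,\pm}\frac{\alpha_k}{2n}\sigma_{ki}^{\pm}.$$

**(iv)** *$\mu\preceq\rho\preceq\nu$ for some purely atomic probability measure $\rho$.*

*Proof.* **(i)⇒(ii).** We show that the probability measures $\sigma\ll\nu$ have only countably many affine hulls. Put $N_{-1}=\emptyset$. For $d=0,\dots,n$, let $\mathcal F_d$ be the set of $d$-dimensional flats $F$ for which $F^\circ:=F\setminus N_{d-1}$ has positive $\nu$-measure, and let $N_d=N_{d-1}\cup\bigcup\mathcal F_d$.

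By induction, $\mathcal F_d$ is countable and $\nu(G\setminus N_d)=0$ for every flat $G$ of dimension at most $d$. Indeed, distinct members of $\mathcal F_d$ meet in dimension less than $d$, so the sets $F^\circ$ are disjoint up to null sets. This gives countability, and the second assertion follows from the definition of $\mathcal F_d$.

In particular, the sets $F^\circ$ cover $\nu$-almost all of $\mathbb R^n$, and $\nu|_{F^\circ}$ vanishes on proper subflats of $F$. Let $\sigma\ll\nu$. If $\sigma(F^\circ)>0$, then $\nu(F^\circ\cap\operatorname{aff}\sigma)>0$, so $F\subset\operatorname{aff}\sigma$. These flats $F$ together carry $\sigma$. Therefore $\operatorname{aff}\sigma$ is their affine span, and hence the affine span of finitely many of them. This leaves countably many possibilities.

**(ii)⇒(iii).** Fix $D>\operatorname{diam}(\operatorname{supp}\nu)$. After discarding a null set, each $\pi_x$ is carried by $\operatorname{supp}\nu$ and has barycenter $x$. Let $\Sigma_x$ be its covariance matrix. Then $\operatorname{aff}\pi_x=x+\operatorname{ran}\Sigma_x$.

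We can therefore split a conull set into countably many Borel sets $X_k$ of positive measure, each with the following property. There are a flat $L$ and a number $\delta>0$, depending on $k$, such that
$$\operatorname{aff}\pi_x=L\ \text{ and }\ \Sigma_x\ge\delta P\quad(x\in X_k),\qquad \operatorname{diam}X_k\le\frac{\delta}{2nD}.$$
Here $P$ is the orthogonal projection onto the direction space $V$ of $L$.

Fix $k$ and put $\sigma=\alpha_k^{-1}\int_{X_k}\pi_x\,d\mu(x)$. This measure is carried by $L$ and has barycenter $c=\alpha_k^{-1}\int_{X_k}x\,d\mu$. Its covariance matrix satisfies
$$\Sigma\ge\alpha_k^{-1}\int_{X_k}\Sigma_x\,d\mu\ge\delta P.$$
So $\Sigma$ has range $V$ and is invertible on $V$, with inverse of norm at most $1/\delta$.

Let $c_k=c$, let $z_{ki}$ be the $i$-th column of $\Sigma/D$, and define
$$d\sigma_{ki}^\pm(y)=\Big(1\pm\frac{(y-c)_i}{D}\Big)d\sigma(y),\qquad (t_{ki}(x))_{i=1}^n=D\,(\Sigma|_V)^{-1}(x-c).$$
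If $V=0$, take $t_{ki}=0$. Each $\sigma_{ki}^\pm$ is a probability measure with barycenter $c\pm z_{ki}$, and the average of these $2n$ measures is $\sigma$. Since $|x-c|\le\operatorname{diam}X_k$, we have $|t_{ki}|\le1/(2n)$. The three identities in (iii) follow from the definitions.

**(iii)⇒(iv).** Put $\rho=\sum_{k,i,\pm}\frac{\alpha_k}{2n}\delta_{c_k\pm z_{ki}}$. Jensen's inequality gives $\rho\preceq\nu$. Each $x\in X_k$ is the convex combination
$$x=\sum_{i,\pm}\Big(\frac1{2n}\pm\frac{t_{ki}(x)}2\Big)(c_k\pm z_{ki}).\tag{1}$$
Applying a convex function and integrating gives $\mu\preceq\rho$.

**(iv)⇒(i).** Take martingale kernels $\kappa$ from $\mu$ to $\rho$ and $\kappa'$ from $\rho$ to $\nu$. For each atom $y$ of $\rho$ we have $\rho(\{y\})\kappa'_y\le\nu$. For almost every $x$, the measure $\kappa_x$ is carried by these atoms. So $\pi_x=\sum_y\kappa_x(\{y\})\kappa'_y$ is a martingale kernel from $\mu$ to $\nu$ with $\pi_x\ll\nu$. ∎

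## 4. Proof of Theorem A and the Corollary

It suffices to prove the general statement, since a commuting tuple lies in some masa $B$. Fix $S$ and $a$.

Call a pair of projections $e\in A$, $q\in M$ *admissible* if $\tau(e)=\tau(q)>0$ and there is a masa $B\subset qMq$ with
$$\mu_{ae}\lhd\mu_{E_B(qSq)}.$$
The two distributions are computed in $eMe$ and $qMq$ respectively. By hypothesis, $(1,1)$ is admissible.

**Lemma 5.** *If $(e,q)$ is admissible, there are countably many partial isometries $v_k$ and admissible pairs $(e_k',q_k')$ such that $f_k=v_k^*v_k\in A$ and*
$$e=\sum_k(f_k+e_k'),\qquad q=\sum_k(v_kv_k^*+q_k'),\qquad E(v_k^*Sv_k)=af_k,\qquad \sum_k\tau(f_k)=\frac{\tau(e)}{4n}.$$

*Proof.* **Step 1: decomposition.** Let $b=E_B(qSq)$, and apply Proposition 4(iii) to $\mu=\mu_{ae}$ and $\nu=\mu_b$. Put $e_k=1_{X_k}(a)e$. The elements
$$g_{ki}^\pm=\frac{\alpha_k}{2n}\,\frac{d\sigma_{ki}^\pm}{d\nu}(b)\in B_+$$
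have sum $q$. Also $\tau(gS)=\tau(gb)$ for $g\in B$. So Lemma 1 gives a partition $(q_{ki}^\pm)$ of $q$ with
$$\tau(q_{ki}^\pm)=\frac{\tau(e_k)}{2n},\qquad m(q_{ki}^\pm)=c_k\pm z_{ki}.$$

Fix $k$. Write $c,z_i,q_i^\pm$ for the data with index $k$, and put $t_i=t_{ki}(a)e_k\in A$. Then
$$ae_k=ce_k+\sum_it_iz_i,\qquad \tau(t_i)=0,\qquad\|t_i\|\le\frac1{2n}.$$

**Step 2: a partial solution.** By Lemma 1 in $Ae_k$, there is a projection $f=f_k\in Ae_k$ with
$$\tau(f)=\frac{\tau(e_k)}{4n},\qquad \tau(ft_i)=0\quad(1\le i\le n).$$
By Lemma 1 again, split $q_i^\pm=r_i^\pm+s_i^\pm$ into two projections, each of trace $\tau(f)$ and mean $c\pm z_i$.

Apply Lemma 3 to the $2n$ projections $r_i^\pm$ and the weights $(\frac1{2n}\pm\frac{t_i}2)f$. By (1), we obtain $v_k$ with
$$v_k^*v_k=f,\qquad v_kv_k^*\le\sum_{i,\pm}r_i^\pm,\qquad E(v_k^*Sv_k)=af.$$

**Step 3: the remainder is admissible.** The projection $s_0=\sum_{i,\pm} r_i^\pm-v_kv_k^*$ has trace $(2n-1)\tau(f)$, and
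$$\tau(s_0S)=2n\,\tau(f)c-\tau(af)=(2n-1)\tau(f)c.$$
So $m(s_0)=c$. Put
$$e_k'=e_k-f,\qquad q_k'=s_0+\sum_{i,\pm}s_i^\pm,\qquad \rho=\frac{2n-1}{4n-1}\,\delta_c+\frac1{4n-1}\sum_{i,\pm}\delta_{c\pm z_i}.$$
Both $e_k'$ and $q_k'$ have trace $(4n-1)\tau(f)$.

Choose a masa $B'\subset q_k'Mq_k'$ containing $s_0$ and all the $s_i^\pm$, and let $b'=E_{B'}(q_k'Sq_k')$. The expectation of $b'$ onto the span of these $2n+1$ projections has distribution $\rho$. Hence $\rho\preceq\mu_{b'}$.

On the other hand,
$$ae_k'=\frac{2n-1}{4n-1}\,c\,e_k'+\sum_{i,\pm}\Big(\frac1{4n-1}\pm\frac{t_i}2\Big)(c\pm z_i)\,e_k'.$$
The weights are nonnegative because $\|t_i/2\|\le1/(4n)$, and they sum to $e_k'$. Since $\tau(t_ie_k')=0$, Jensen's inequality gives $\mu_{ae_k'}\preceq\rho$. By Proposition 4, $(e_k',q_k')$ is admissible. ∎

*Proof of Theorem A.* Apply Lemma 5 to $(1,1)$, then to all the resulting admissible pairs, and so on. After $N$ rounds, the remaining projections on either side have total trace $(1-\frac1{4n})^N$.

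We obtain countably many partial isometries $v_j$. Their initial projections $f_j\in A$ form a partition of $1$, and so do their final projections. Thus $u=\sum_jv_j$ converges strongly to a unitary. For every $j$,
$$E(u^*Su)f_j=E(f_ju^*Suf_j)=E(v_j^*Sv_j)=af_j.$$
Hence $E(u^*Su)=a$. ∎

*Proof of the Corollary.*

1. Take $\rho=\mu_a$ or $\rho=\mu_S$ in Proposition 4(iv).

2. Choose a partition $Q=(q_1,\dots,q_m)$ of $1$ with $\tau(q_i)=\tau(\lambda_i)$. Let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of $\mathbb R^m$. For convex $\varphi$,
$$\tau(\varphi(\lambda))\le\sum_i\tau(\lambda_i)\varphi(\epsilon_i)=\tau(\varphi(Q)).$$
So $\lambda\prec Q$, and part 1 applies.

3. Apply part 2 to the elements $\lambda_I=\prod_{i\in I}a_i\prod_{i\notin I}(1-a_i)$, where $I\subset\{1,\dots,n\}$. Put $P_i=\sum_{I\ni i}p_I$.

4. The case $t=0$ follows from part 1. For $t>0$, let $\pi$ be a martingale kernel from $\mu_a$ to $\mu_S$. To the point $tx+(1-t)\tau(S)$ assign the measure $t\pi_x+(1-t)\mu_S$. This is a martingale kernel from the distribution of $ta+(1-t)\tau(S)$ to $\mu_S$. Almost all its affine hulls equal $\operatorname{aff}\mu_S$, so Proposition 4(ii) holds. ∎

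## 5. Proof of Theorem B

We construct a diffuse abelian algebra $B$ for which $L^2(M)$ is a coarse $B$–$A$ bimodule. The idea comes from Popa's work on coarse pairs [P2]. The case we need has a short proof.

Fix contractions $x_1,x_2,\dots\in M$ whose span is dense in $L^2(M)$.

**Claim.** *Given a projection $p\ne0$, an integer $K$ and $\varepsilon>0$, there is a self-adjoint $h$ with $h^2=p$, $\tau(h)=0$, and $\|E(x_k^*hx_k)\|_2\le\varepsilon$ for all $k\le K$.*

Choose a partition $e_1,\dots,e_N$ of $1$ in $A$ with $\tau(e_j)=1/N$. Put $b_{jk}=px_ke_jx_k^*p$, so that $0\le\tau(b_{jk})\le1/N$. For self-adjoint $h\in pMp$,
$$\sum_{k\le K}\|E(x_k^*hx_k)\|_2^2\le\sum_{k\le K}\sum_j\|e_jx_k^*hx_ke_j\|_2^2=\sum_{k\le K}\sum_j\tau(hb_{jk}hb_{jk}).\tag{2}$$

Lemma 2 gives a partition $(p_l)$ of $p$ with $p_lb_{jk}p_l=\frac{\tau(b_{jk})}{\tau(p)}p_l$ for $j\le N$ and $k\le K$. Choose self-adjoint $s_l$ with $s_l^2=p_l$ and $\tau(s_l)=0$. Let $h=\sum_l\pm s_l$, with independent uniform signs. The expected value of the right side of (2) is
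$$\sum_{j,k,l}\tau(s_lb_{jk}s_lb_{jk})=\sum_{j,k}\frac{\tau(b_{jk})^2}{\tau(p)}\le\frac{K}{N\tau(p)}.$$
For large $N$, some choice of signs proves the claim.

Using the claim, construct projections $p_w$ indexed by finite binary words, with $p_\emptyset=1$, $p_w=p_{w0}+p_{w1}$ and $\tau(p_w)=2^{-|w|}$, such that $h_w=p_{w0}-p_{w1}$ satisfies
$$\|E(x_k^*h_wx_k)\|_2\le4^{-|w|}\qquad(k\le|w|).$$
These projections generate a diffuse abelian algebra $B$. The Haar system $\{1\}\cup\{h_w\}$ is orthogonal and has weak* dense span in $B$.

Since $\|2^{|w|}h_w\|_1=1$, the series
$$H_k=1\otimes E(x_k^*x_k)+\sum_w2^{|w|}h_w\otimes E(x_k^*h_wx_k)$$
converges in $L^1(B\bar\otimes A)$ for each $k$. We have
$$\tau(x_k^*gx_kf)=(\tau\otimes\tau)\big(H_k(g\otimes f)\big)\qquad(g\in B,\ f\in A).\tag{3}$$
Indeed, this holds when $g$ is in the Haar system, and both sides are normal in $g$.

Choose $T\in B^n_{sa}$ with distribution $\nu$, and suppose $a=E(u^*Tu)$ for a unitary $u$. Right multiplication by $a$ and left multiplication by $T$ on $L^2(M)$ have a joint spectral measure $\mathsf P$ on $\mathbb R^n\times\mathbb R^n$, with
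$$\langle \mathsf P(X\times Y)x,x\rangle=\tau\big(x^*1_Y(T)\,x\,1_X(a)\big)\qquad(x\in M).$$
By (3), each measure $\langle\mathsf P(\cdot)x_k,x_k\rangle$ is absolutely continuous with respect to $\mu_a\otimes\nu$. So if $(\mu_a\otimes\nu)(\Gamma)=0$, then $\mathsf P(\Gamma)x_k=0$ for all $k$, and hence $\mathsf P(\Gamma)=0$.

It follows that $\pi=\langle\mathsf P(\cdot)u,u\rangle$ is absolutely continuous with respect to $\mu_a\otimes\nu$. Its marginals are $\mu_a$ and $\nu$, and
$$\int_{X\times\mathbb R^n}y\,d\pi(x,y)=\tau\big(u^*Tu\,1_X(a)\big)=\tau\big(a1_X(a)\big)=\int_Xx\,d\mu_a.$$
Disintegrating $\pi$ shows that $\mu_a\lhd\nu$. The reverse inclusion is Theorem A. ∎

## 6. Proof of Theorem C

Write $\nu=\mu_S$. Let $Z$ be its set of atoms and $\nu_c=\nu|_{Z^c}$ its continuous part. If $\nu_c=0$, both equalities follow from part 1 of the Corollary.

We use the standard fact that diffuse abelian von Neumann algebras with separable predual and faithful normal traces of the same finite mass are isomorphic by a trace-preserving map.

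### 6.1. Necessity in part 1

Suppose $\nu_c\ne0$, and choose a projection $f\in A$ of trace $\nu_c(\mathbb R^n)$. We can identify $Af$ with $L^\infty(\nu_c)$, and also with $L^\infty(\nu_c)\bar\otimes L^\infty[0,1]$. Placing the atoms under $1-f$, we obtain $a,a'\in A_{sa}^n$, both with distribution $\nu$, such that
$$1_{Z^c}(a)=1_{Z^c}(a')=f,\qquad W^*(a)f=Af,\qquad W^*(a')f\subsetneq Af.$$
Only the first of these two algebras is maximal abelian in $fMf$. So $a$ and $a'$ are not unitarily conjugate.

Both tuples lie in $\mathcal K(S)$. If $E(u^*Su)=a$, then $\|u^*S_iu\|_2=\|E(u^*S_iu)\|_2$ for each $i$, which forces $u^*Su=a$. The same applies to $a'$. Hence they cannot both lie in $\mathcal D(S)$.

### 6.2. Sufficiency in part 2 when $\nu$ is carried by a line

If $a\prec S$, then $\mu_a$ is carried by the same line, since the distance to a line is convex. So we may assume $n=1$. This case is Ravichandran's theorem [R], and we deduce it from Theorem A.

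Let $\phi,\psi$ be the nondecreasing quantile functions of $\mu_a,\nu$. Put $\Phi(t)=\int_0^t\phi$ and $\Psi(t)=\int_0^t\psi$. The relation $a\prec S$ means that $\Phi\ge\Psi$, with equality at $0$ and $1$. Choose a uniformly distributed $h\in A$ with $a=\phi(h)$. On the set $\{\Phi=\Psi\}$ we have $\phi=\psi$ almost everywhere.

Let $I$ be a component of $\{\Phi>\Psi\}$. Choose a subdivision of $I$, locally finite in $I$, so fine that the piecewise linear interpolant $\widetilde\Psi$ of $\Psi$ satisfies $\widetilde\Psi\le\Phi$. Then $\widetilde\Psi$ is convex and $\Psi\le\widetilde\Psi\le\Phi$, with equality at the endpoints of $I$. So the distribution of $\widetilde\Psi'$ on $I$ is purely atomic and lies between those of $\phi|_I$ and $\psi|_I$ in convex order.

Apply Theorem A to $\phi(h)$ and $\psi(h)$ in each corner $1_I(h)M1_I(h)$. Let $u$ be the sum of the resulting unitaries and the projection $1_{\{\Phi=\Psi\}}(h)$. Then $T=u^*\psi(h)u$ lies in $\mathcal O(S)$ and $E(T)=a$.

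### 6.3. Necessity in part 2

Suppose $\nu_c\neq0$ and $\nu$ is not carried by a line. We construct $a\in\mathcal K(S)\setminus E(\mathcal O(S))$. As in the example of [MR], the aim is to force part of any lift of $a$ to commute with $A$.

**Reduction to $n=2$.** By Fubini's theorem, almost every linear map $P:\mathbb R^n\to\mathbb R^2$ satisfies $(\nu_c\otimes\nu_c)\{(x,y):Px=Py\}=0$. Almost every $P$ also keeps three given noncollinear points of $\operatorname{supp}\nu$ noncollinear. For such a $P$, the measure $P_*\nu$ is neither purely atomic nor carried by a line.

Suppose we have found $a'\in\mathcal K(PS)\setminus E(\mathcal O(PS))$. Let $\pi$ be a martingale kernel from $\mu_{a'}$ to $P_*\nu$, and let $(\nu^y)$ be the disintegration of $\nu$ over $P$. Let $b(x)$ be the barycenter of $\int\nu^y\,d\pi_x(y)$. Then $a=b(a')$ satisfies $Pa=a'$, and $a\prec S$ by Jensen's inequality. If $a=E(T)$ with $T\in\mathcal O(S)$, then $a'=E(PT)$, a contradiction. So we may assume $n=2$.

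**Lemma 6.** *There are disjoint Borel sets $X,X'\subset\mathbb R^2$ with $X\cap Z=\emptyset$, a constant $\gamma>0$, and positive measures $\nu_w$ and nonconstant affine functions $\ell_w$ indexed by finite binary words, such that:*

(a) *$\nu_\emptyset=\nu$ and $\nu_w=\nu_{w0}+\nu_{w1}$, where $\nu_{w0}$ is carried by $\{\ell_w\le0\}$ and $\nu_{w1}$ by $\{\ell_w\ge0\}$;*

(b) *the restriction of $\nu$ to the line $\{\ell_w=0\}$ is a multiple, possibly zero, of a point mass;*

(c) *$\nu_w(X)\ge\gamma2^{-|w|}$ and $\nu_w(X')\ge\gamma2^{-|w|}$.*

*Proof.* We find $X,X'$ of positive measure with the following property. Any $\sigma\le\nu$ with $\sigma(X),\sigma(X')>0$ can be cut as in (a) and (b) so that $\sigma(X)$ and $\sigma(X')$ are both divided as nearly in half as we wish. We then cut recursively, giving each side at level $j$ a fraction at least $\frac12(1-2^{-j-1})$ of both masses. Since $\prod_{j\ge0}(1-2^{-j-1})>0$, this gives (c).

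Only countably many lines have positive $\nu_c$-measure. Call these lines *charged*, and let $Y$ be their union. Note also that all but countably many lines in a given direction are $\nu$-null.

*Case 1: $\nu_c(Y^c)>0$.* The restriction of $\nu$ to $(Y\cup Z)^c$ vanishes on every line. Split this set into $X$ and $X'$, both of positive measure. By the ham sandwich theorem, some line bisects both $\sigma|_X$ and $\sigma|_{X'}$. Cut along a sufficiently close $\nu$-null parallel line.

*Case 2: there are distinct charged lines $L,L'$.* Put $X=L\setminus(Z\cup L')$ and $X'=L'\setminus(Z\cup L)$. Choose points of $L\setminus L'$ and $L'\setminus L$ that nearly bisect the atomless measures $\sigma|_X$ and $\sigma|_{X'}$. The line joining them is transverse to both $L$ and $L'$. Cut along a sufficiently close $\nu$-null parallel line.

*Case 3: neither case holds.* Then $\nu_c$ is carried by one line $L$, so $\nu$ has an atom $z\notin L$. Put $X=L\setminus Z$ and $X'=\{z\}$. All but countably many lines through $z$ carry no $\nu$-mass outside $z$. Choose such a line meeting $L$ at a point that nearly bisects $\sigma|_X$. Cut along it, giving half of the mass at $z$ to each side. ∎

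**Construction of $a$.** Let $\Omega=\{0,1\}^{\mathbb N}$, with cylinder sets $[w]$ and fair coin measure $\beta$. Define a probability measure $\theta$ on $\Omega$ by $\theta([w])=\nu_w(\mathbb R^2)$, and let $\Omega_0$ be the complement of its set of atoms. Then $\beta(\Omega_0)=1$. By (c), $\theta\ge\gamma\beta$, so $\theta(\Omega_0)>0$.

Embed $L^\infty(\Omega,\theta)$ in $A$, preserving the trace, so that $f=1_{\Omega_0}$ satisfies
$$Af=L^\infty(\Omega_0,\theta).$$
Put $e_w=1_{[w]}\in A$, and let $c_w$ be the barycenter of $\nu_w/\nu_w(\mathbb R^2)$. The tuples $\sum_{|w|=j}c_we_w$ form a bounded martingale. Each is majorized by $S$, by Jensen's inequality. Their limit $a$ therefore satisfies
$$a\prec S,\qquad \tau(e_wa)=\int y\,d\nu_w(y)\quad\text{for all }w.$$

**The tuple $a$ has no lift.** Suppose $T\in\mathcal O(S)$ and $E(T)=a$. Define positive measures $\nu_w'(C)=\tau(e_w1_C(T))$. Then $\nu'_w$ has the same mass and first moment as $\nu_w$, and $\nu_w'=\nu_{w0}'+\nu_{w1}'$.

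We show by induction that $\nu_w'=\nu_w$. This holds for the empty word. If it holds for $w$, then $0\le\nu'_{w1}\le\nu_w$ and
$$\int\ell_w\,d\nu'_{w1}=\int\ell_w\,d\nu_{w1}=\int\max(\ell_w,0)\,d\nu_w.$$
So $\nu'_{w1}$ equals $\nu_w$ on $\{\ell_w>0\}$ and vanishes on $\{\ell_w<0\}$. Thus $\nu'_{w1}$ and $\nu_{w1}$ agree off the line $\{\ell_w=0\}$. By (b) and the equality of masses, they also agree on that line. Subtracting gives $\nu'_{w0}=\nu_{w0}$.

For a word $w$ of length $j$, let $C_w$ be the intersection of the $j$ open half-planes selected by its successive letters. If $w'\ne w$ has the same length, then $\nu_{w'}(C_w)=0$ by (a). Hence $\tau(e_{w'}1_{C_w}(T))=0$, and so $1_{C_w}(T)\le e_w$.

Since $X$ contains no atoms, (b) shows that the sets $C_w$ with $|w|=j$ cover $\nu$-almost all of $X$. Therefore
$$p:=1_X(T)=\sum_{|w|=j}1_{X\cap C_w}(T)$$
commutes with every $e_w$ of length $j$. As $j$ is arbitrary, $p$ commutes with $L^\infty(\Omega,\theta)$, and in particular with $Af$. Since $Af$ is maximal abelian in $fMf$, we get $pf=1_G$ for some Borel set $G\subset\Omega_0$.

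By (c), $\tau(e_wp)=\nu_w(X)$ and $\tau(e_w(1-p))\ge\nu_w(X')$ are both at least $\gamma\beta([w])$. These inequalities between measures on $\Omega$ extend from cylinders to all Borel sets. Thus
$$0=\tau(1_G(1-p))\ge\gamma\beta(G),\qquad 0=\tau(1_{\Omega_0\setminus G}\,p)\ge\gamma\beta(\Omega_0\setminus G).$$
This contradicts $\beta(\Omega_0)=1$, and completes the proof of Theorem C. ∎
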